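\documentclass[11pt, letterpaper]{amsart}
\usepackage{mathtools}
\usepackage{amsthm,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\qav}{\langle q\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
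\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[The Stokes Conjecture with Arbitrarily Many Bubbles]{The Stokes Conjecture for Water Waves with Arbitrarily Many Bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For weak solutions of the steady, planar, irrotational water wave problem with the natural gradient bound, we prove that every stagnation point of the free surface is a corner of $120^\circ$. Nothing is assumed about the topology of the air region. This rules out the horizontally flat singularities left open by Varvaruca-Weiss. The proof turns a link between free boundaries and minimal doublings, used by Hines-Kolesar-McGrath to construct solutions with many small holes, into an obstruction.
\end{abstract}
\maketitle

\section{Introduction}
\label{Sintro}

Stokes \cite{Stokes} predicted in 1880 that the crest of a steady gravity wave of greatest height is a corner of $120^\circ$. Amick-Fraenkel-Toland \cite{AFT} and Plotnikov \cite{Plotnikov} proved this for symmetric waves with monotone profiles. Varvaruca-Weiss \cite{VW} dispensed with symmetry and monotonicity, but needed the air to have locally finitely many components. Here we remove that hypothesis. Our starting point is the description of free boundaries with many small holes that Hines-Kolesar-McGrath \cite{HKM} drew from the theory of minimal doublings.

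We use the formulation of \cite{VW}, in which gravity points upward and the fluid can come to rest on its surface only at height $y=0$. In an open set $\Omega\subset\R^2$, the stream function $u\geq 0$ satisfies
\begin{equation}
\label{Ewave}
\Delta u=0\quad\text{in}\quad \Omega\cap\{u>0\},
\qquad
|\nabla u|^2=y\quad\text{on}\quad\Omega\cap\partial\{u>0\}.
\end{equation}
A \emph{weak solution} is a nonnegative $u\in C(\Omega)\cap W^{1,2}_{\mathrm{loc}}(\Omega)$ with three properties. It vanishes on $\{y\leq0\}$. It is stationary for $\int(|\nabla u|^2+y\chi_{\{u>0\}})$ under compactly supported domain variations. In $\{y>0\}$, its free boundary is locally a $C^{2,\alpha}$ curve and \eqref{Ewave} holds classically. The \emph{stagnation points} are the points of $\Omega\cap\partial\{u>0\}$ with $y=0$. We assume throughout the natural growth condition
\begin{equation}
\label{Egrowth}
|\nabla u|^2\leq C_0\,y^+\quad\text{in }\Omega,\text{ for some constant } C_0 .
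\end{equation}

Suppose the origin is a stagnation point. For $C_0=1$, Varvaruca-Weiss \cite[Theorem B]{VW} found two alternatives as $r\to0$. In the first, $r^{-3/2}u(r\,\cdot)$ converges to the \emph{Stokes corner flow}, given in polar coordinates by
\begin{equation}
\label{Estokes}
u_*:=\tfrac{\sqrt2}{3}\rho^{3/2}\cos\big(\tfrac32(\theta-\tfrac\pi2)\big)\,\chi_{\{\pi/6<\theta<5\pi/6\}} .
\end{equation}
In the second, the point is \emph{horizontally flat}: $r^{-3/2}u(r\,\cdot)$ tends to zero, and suitable multiples of $u(r\,\cdot)$ tend to $\rho^N|\sin N\theta|\chi_{\{y>0\}}$ for an integer $N\geq2$. Such a limit has a crease along each ray $\theta=k\pi/N$ with $0<k<N$, and a crease can only come from infinitely many air bubbles lined up along the ray. Varvaruca-Weiss noted that they saw no obvious obstruction to this picture, which leaves the following problem.

\begin{question}[after Varvaruca-Weiss]
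Can a weak solution of \eqref{Ewave} have a horizontally flat stagnation point?
\end{question}

The answer is no, and the structure near a stagnation point is always the one Stokes described.

\begin{theorem}
\label{Tmain}
Let $u$ be a weak solution of \eqref{Ewave} satisfying \eqref{Egrowth}, and let $z_0=(x_0,0)$ be a stagnation point. Then:
\begin{enumerate}
\item $r^{-3/2}u(z_0+r\,\cdot)\to u_*$ locally uniformly as $r\to0$.
\item Near $z_0$ we have $\{u>0\}=\{y>\varphi(x)\}$, where $\varphi$ is continuous, is $C^1$ away from $x_0$, and satisfies $\varphi'(x)\to\pm1/\sqrt3$ as $x\to x_0^\pm$.
\end{enumerate}
In particular, the stagnation points and the components of $\{u=0\}$ are locally finite in $\Omega$.
\end{theorem}

Thus the finiteness hypothesis of \cite{VW} is automatically satisfied. The main step excludes a single crease, and it does not depend on the particular form of the Bernoulli condition. Classical solutions are defined precisely in Definition \ref{dsol}.

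\begin{theorem}
\label{Tsector}
Let $\Sigma=\{z\in\C:0<|z|<1,\ |\arg z|<\beta\}$, where $0<\beta\leq\pi/2$, and let $N>0$. Let $Q\in C^1(\Sigma)$ be positive, with $|z||\nabla\log Q|$ bounded, and let $u$ be a classical solution on $\Sigma$ of
\begin{equation}
\label{Ebern}
\Delta u=0\quad\text{in}\quad\{u>0\},
\qquad
|\nabla u|=Q\quad\text{on}\quad\partial\{u>0\}.
\end{equation}
Then there is no function $S:(0,1)\to(0,\infty)$ such that, as $r\to0$,
\begin{equation}
\label{Ecrease}
\frac{u(rz)}{S(r)}\to|\im z^N|\quad\text{in } L^1_{\mathrm{loc}}(\Sigma)
\qquad\text{and}\qquad
\frac{S(r)}{rQ(r)}\to0 .
\end{equation}
\end{theorem}

Theorem \ref{Tsector} places no restriction on the shapes, sizes or spacing of the bubbles, and requires no rate of convergence. The Bernoulli condition must, however, hold on the whole free boundary: functions which are merely stationary can have horizontally flat points (Remark \ref{Rsharp}).

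\subsection{Degenerate points of Bernoulli problems}
When the free surface is a single curve, conformal mapping reduces \eqref{Ewave} to a nonlinear integral equation. This is the setting of \cite{AFT, Plotnikov} and of the study of stagnation sets by Shargorodsky-Toland \cite{ST}. Varvaruca-Weiss \cite{VW} worked instead in the physical plane, with a monotonicity formula and a frequency formula. They later extended their approach to flows with vorticity \cite{VWvort} and to axisymmetric flows \cite{VWaxi}. We treat only planar irrotational flow. To our knowledge, all earlier results which exclude horizontally flat points for non-minimizing solutions of \eqref{Ewave} restrict the topology of the free boundary.

Creases also appear in the one-phase problem, where $Q\equiv1$. Kriventsov-Weiss \cite{KW} showed that the points at which non-minimizing solutions have full density form a rectifiable set. The periodic rows of hollow vortices of Baker-Saffman-Sheffield \cite{BSS} look like creases from far away, and Traizet \cite{Traizet} identified them with Scherk's minimal surfaces. The homogeneous solutions of \cite{HKM} restrict to functions on $\Sph^2$ which, after normalization, approach a function creased along the equator. See \cite{FR} for a survey of the one-phase problem. These examples show that a crease can be approximated very well at any one scale, so a proof of Theorem \ref{Tsector} has to compare different scales.

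\subsection{Outline of the method}
The idea we take from \cite{HKM} is that a solution with many tiny holes behaves like one half of a minimal doubling, with the holes in the role of the catenoidal necks. It is therefore governed by the objects of Kapouleas's Linearized Doubling \cite{KapSph}. Each hole acts as a logarithmic singularity of some \emph{strength} $\tau$, and a \emph{matching equation} ties $\tau$ to the value of the solution nearby.

As a model, take a periodic row of small round holes on the $x$-axis, with slope one far from the axis and with $Q$ large. The holes have radius about $\tau/Q$ and spacing $\pi\tau$, and matching gives
\begin{equation}
\label{Emodel}
u\approx\tau\log\big|Q\sin(z/\tau)\big|,
\qquad\text{so that}\qquad
u\approx|y|+\tau\log(Q/2)\quad\text{for } |y|\gg\tau .
\end{equation}
The two halves of the crease are thus lifted by an \emph{offset} which exceeds $\tau$ by the large factor $\log Q$.

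The necks of a doubling must also balance horizontally \cite{KapSurvey, TraizetNo}. In \cite{HKM} this is automatic by symmetry. Along a ray it is a real constraint, and we show that it forces the offset to be constant along the row, up to errors of the size of the strengths. At the vertex of the sector the offset is zero. A hole which is strong compared with all the holes nearer the vertex is then impossible: balancing says that its offset is at most $C\tau$, and matching says that it is at least of order $\tau\log Q$. The rescaled coefficient $Q$ tends to infinity by \eqref{Ecrease}.

The proof never uses \eqref{Emodel}. Matching is replaced by an inequality valid for holes of any shape. Balancing is replaced by the classical $\dbar$-equation for $(u_x-iu_y)^2$. Two difficulties remain. The first is that stray holes could lie away from the row. We exclude them by an iteration of De Giorgi type, using the symmetrization of Delort and Schochet \cite{Delort, Schochet} for vorticities of one sign. (The related theorem of Evans-M\"uller \cite{EM} is used in \cite{VW}.) The second is that the strengths could decay faster than any power of the distance to the vertex. We handle this by a point selection, and by absorbing the field of the larger holes into a holomorphic function.

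\subsection{Outline of the paper}
Section \ref{Snot} fixes notation and derives the balancing equation. Section \ref{Sholes} proves the matching inequality and confines the holes to a neighborhood of the crease. Section \ref{Soffset} defines the offset, shows in Lemma \ref{Ltransport} that it is almost conserved, and bounds it from below in Proposition \ref{Pcore}. Section \ref{Sstag} proves Theorem \ref{Tsector} and then Theorem \ref{Tmain}.

\section{Elementary Identities and Notation}
\label{Snot}

\subsection{Classical solutions}
\begin{notation}
We write $z=x+iy$, $\partial=\frac12(\partial_x-i\partial_y)$ and $\dbar=\frac12(\partial_x+i\partial_y)$. The open disk with center $z$ and radius $t$ is $B_t(z)$, and $B_t:=B_t(0)$. Integrals with no measure indicated are with respect to area. The letter $C$ denotes absolute constants, which may change from line to line.
\end{notation}

\begin{definition}
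\label{dsol}
Let $U\subset\C$ be open and convex, and let $Q\in C^1(U)$ be positive. A \emph{classical solution} of \eqref{Ebern} on $U$ is a continuous function $u\geq0$ such that
\begin{enumerate}[label={(\roman*)}]
\item $u$ is harmonic in $\{u>0\}$;
\item $\Gamma:=U\cap\partial\{u>0\}$ is a one-dimensional $C^2$ submanifold of $U$, without boundary and possibly disconnected; and
\item on each side of $\Gamma$ where it is positive, $u$ is $C^1$ up to $\Gamma$, with $|\nabla u|=Q$ on $\Gamma$.
\end{enumerate}
We call $u$ \emph{admissible} if also $|\nabla\log Q|\leq1$. To any classical solution we associate
\begin{equation*}
p:=2\partial u,\quad q:=p^2,\quad \sigma:=\Delta u,\quad \mu:=Q^2\chi_{\{u=0\}}\,dx\,dy,\quad b:=\partial\log Q^2 .
\end{equation*}
\end{definition}

A classical solution is locally Lipschitz, $du=\re(p\,dz)$, and $p=0$ almost everywhere on $\{u=0\}$. The distribution $\sigma=2\dbar p$ is a measure on $\Gamma$, with density $Q$ or $2Q$ with respect to length. Testing it against a cutoff function gives
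\begin{equation}
\label{Esigma}
\sigma(B_t(z))\leq\frac Ct\int_{B_{2t}(z)}|p| .
\end{equation}
For admissible solutions we have $|b|\leq1$.

\begin{remark}
\label{Rscale}
If $\Psi$ is conformal and $c>0$, then $c\,u\circ\Psi$ is a classical solution with coefficient $c|\Psi'|\,Q\circ\Psi$. In particular, admissibility is preserved by $u\mapsto c\,u(z_0+t\,\cdot)$ when $t\leq1$. Replacing $u$ by $cu$ multiplies $\sigma$ by $c$ and $\mu$ by $c^2$.
\end{remark}

We will twice use a standard compactness property.

\begin{lemma}
\label{Lcompact}
A sequence of subharmonic functions which is bounded in $L^1_{\mathrm{loc}}$ has a subsequence converging in $W^{1,1}_{\mathrm{loc}}$.
\end{lemma}
\begin{proof}
The Laplacians have locally bounded mass. On a disk, each function is therefore the logarithmic potential of a measure of bounded mass, plus a harmonic function bounded in $L^1$. Convolution with the locally integrable kernels $\log|z|$ and $1/z$ takes such measures into a compact subset of $L^1_{\mathrm{loc}}$.
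\end{proof}

\subsection{The balancing equation}
\begin{lemma}[Balancing]
\label{Lbal}
A classical solution satisfies $\dbar q=-\partial\mu+b\mu$. That is,
\begin{equation}
\label{Ebal}
\int q\,\dbar\phi=-\int(\partial\phi+b\phi)\,d\mu
\qquad\text{for all }\phi\in C^1_c(U;\C).
\end{equation}
\end{lemma}
\begin{proof}
The function $q$ is holomorphic on $\{u>0\}$. Its boundary value on $\Gamma$ is $Q^2\bar n^2$, where $n\in\C$ is the unit normal pointing into $\{u>0\}$. By the divergence theorem, the left side of \eqref{Ebal} equals $-\frac12\int Q^2\phi\,\bar n\,ds$. The integral may be taken over the arcs of $\Gamma$ where $u$ is positive on only one side, because the two contributions of any other arc cancel. The right side of \eqref{Ebal} is $-\int_{\{u=0\}}\partial(Q^2\phi)$, which equals the same boundary integral.
\end{proof}

\begin{definition}
\label{dT}
The Cauchy transform of a compactly supported measure $\nu$ is
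\[
\Ccal\nu(z):=\frac1\pi\int\frac{d\nu(\zeta)}{z-\zeta},
\qquad\text{so that}\qquad\dbar\Ccal\nu=\nu .
\]
For a Borel set $V\Subset U$, let $\mu_V$ be the restriction of $\mu$ to $V$, and set
\[
\Tcal_V:=-\partial\Ccal\mu_V+\Ccal(b\mu_V).
\]
\end{definition}

\begin{lemma}[Properties of $\Tcal_V$]
\label{LT}
Let $u$ be admissible.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $V$ is open, then $q-\Tcal_V$ is holomorphic on $V$.
\item Outside the support of $\mu_V$, the function $\Tcal_V$ is holomorphic and
\[
\Tcal_V(z)=\frac1\pi\int_V\Big(\frac1{(z-\zeta)^2}+\frac{b(\zeta)}{z-\zeta}\Big)d\mu(\zeta).
\]
\item $\int_{B_t(z)}|\Tcal_V|^{1/2}\leq Ct\,\mu(V)^{1/2}$ for all $z$ and all $t\leq1$.
\item $\big|\int_{B_t(z)}\Tcal_V\big|\leq C\mu(V)$ for all $z$ and all $t\leq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (i) is Lemma \ref{Lbal} combined with Weyl's lemma, and (ii) is immediate. The term $\Ccal(b\mu_V)$ satisfies (iii) and (iv), because its $L^1$ norm on $B_t(z)$ is at most $Ct\mu(V)$. The operator $\partial\Ccal$ is the Beurling transform \cite[Chapter 4]{AIM}. It is of weak type $(1,1)$, which gives (iii) by integrating the distribution function. It is symmetric for the bilinear pairing on $L^2$, and it maps the indicator function of a disk to a function of modulus at most one. This gives (iv).
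\end{proof}

\section{Holes}
\label{Sholes}

\subsection{The matching inequality}
\begin{definition}
A \emph{hole} of a classical solution is a compact component $H$ of $\{u=0\}$. Its \emph{strength} is $\tau_H:=\sigma(H)/2\pi$.
\end{definition}

\begin{lemma}[Matching]
\label{Lhole}
Let $u$ be admissible. Each compact subset of $U$ meets only finitely many holes, and each hole $H$ with $\diam H\leq1/4$ has these properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $0<\diam H\leq\pi\tau_H/\min_HQ$.
\item $\mu(H)\leq\tau_H\,\sigma(H)$.
\item If $z\in H$ and $B_t(z)\Subset U$, then
\[
\frac1{\pi t^2}\int_{B_t(z)}u\ \geq\ \tau_H\Big(\log\frac t{\diam H}-\frac12\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The boundary of a hole $H$ lies in $\Gamma$. A component of $\Gamma$ which meets $H$ is contained in $H$, so it is a Jordan curve. By the maximum principle $u$ vanishes inside this curve, and hence $u$ is positive just outside it. Thus $H$ is a closed Jordan domain bounded by a component of $\Gamma$. Since $\Gamma$ is a submanifold which is closed in $U$, its components are locally finite, and so are the holes.

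The length $\ell$ of $\partial H$ is at most $\sigma(H)/\min_HQ$, and $\diam H\leq\ell/2$. This proves (i). Admissibility gives $\max_HQ^2\leq2\min_HQ^2$, so the isoperimetric inequality yields
\[
\mu(H)\leq\max_HQ^2\cdot\frac{\ell^2}{4\pi}\leq\frac{\sigma(H)^2}{2\pi},
\]
which is (ii). Finally, $u(z)=0$, so the mean of $u$ over $\partial B_s(z)$ is
\[
\frac1{2\pi}\int_0^s\sigma(B_r(z))\frac{dr}r\ \geq\ \tau_H\log\frac s{\diam H}.
\]
Averaging over $s\in(0,t)$ with weight $2s/t^2$ proves (iii).
\end{proof}

\subsection{The location of the holes}
A small hole in a nearly uniform gradient field cannot be balanced. The next result makes this precise, and it is uniform in the size of $Q$.

\begin{prop}
\label{Pclear}
There is an absolute constant $\eta_0>0$ with the following property. If $u$ is admissible on $B_1$, $e\in\C$ has modulus one, and $\int_{B_1}|p-e|\leq\eta_0$, then $u>0$ on $B_{1/4}$ and $|p(0)-e|\leq1/10$.
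\end{prop}
\begin{proof}
For $k\geq0$ put $r_k:=\frac14+2^{-k-1}$ and $\rho_k:=\frac12(r_k+r_{k+1})$. Let $\sigma_k$ be the restriction of $\sigma$ to $B_{r_k}$, and let $s_k$ be its mass. The function
\[
g_k:=p-\tfrac12\Ccal\sigma_k
\]
is holomorphic on $B_{r_k}$. Since $\sigma=2\dbar(p-e)$, we have $s_0\leq C\eta_0$. Hence $g_0-e$ has $L^1$ norm at most $C\eta_0$ on $B_{r_0}$, and $|g_0-e|\leq C\eta_0$ on $B_{\rho_0}$. Also $g_{k+1}-g_k=\frac12\Ccal(\sigma_k-\sigma_{k+1})$ is bounded by $C2^ks_k$ on $B_{\rho_{k+1}}$. Therefore
\begin{equation}
\label{Egk}
|g_k-e|\leq C\eta_0+C\sum_{j<k}2^js_j\qquad\text{on }B_{\rho_k}.
\end{equation}

The set $\{u=0\}$ has area at most $\eta_0$, because $|p-e|=1$ almost everywhere on it. Its perimeter in $B_{r_k}$ is at most $s_k/\inf_{B_1}Q$, and $\sup_{B_1}Q\leq C\inf_{B_1}Q$. For small $\eta_0$, the relative isoperimetric inequality in $B_{r_k}$ thus gives
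\begin{equation}
\label{Erel}
\mu(B_{r_k})\leq Cs_k^2 .
\end{equation}

We claim that $s_k\leq4^{-k}s_0$ for all $k$. Suppose this holds up to the index $k$. If $\eta_0$ is small, then $|g_k-e|\leq1/2$ on $B_{\rho_k}$ by \eqref{Egk}. Choose $\phi\in C_c^\infty(B_{\rho_k};[0,1])$ with $\phi=1$ on $B_{r_{k+1}}$ and $|\nabla\phi|\leq C2^k$. Expand $q=(g_k+\frac12\Ccal\sigma_k)^2$, and use
\[
\frac1{(z-\zeta)(z-\zeta')}=\frac1{\zeta-\zeta'}\Big(\frac1{z-\zeta}-\frac1{z-\zeta'}\Big),
\qquad
\int\frac{\dbar\phi(z)}{z-\zeta}=-\pi\phi(\zeta).
\]
The result is
\[
\int q\,\dbar\phi=-\int g_k\phi\,d\sigma-\frac1{4\pi}\iint\frac{\phi(\zeta)-\phi(\zeta')}{\zeta-\zeta'}\,d\sigma_k(\zeta)\,d\sigma_k(\zeta').
\]
Fubini's theorem applies here because $\sigma_k$ has bounded density on a compact part of $\Gamma$, and so has finite logarithmic energy. Combining this identity with \eqref{Ebal} and \eqref{Erel}, we obtain
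\[
\tfrac12s_{k+1}\leq\re\Big(\bar e\int g_k\phi\,d\sigma\Big)\leq C2^ks_k^2\leq C\eta_0s_k .
\]
So $s_{k+1}\leq s_k/4$ when $\eta_0$ is small, and the claim follows.

Consequently $\sigma(B_{1/4})=0$, and $\Gamma$ misses $B_{1/4}$. As $\{u=0\}$ has small area, $u$ is positive and harmonic on $B_{1/4}$. The bound on $p(0)$ follows from the mean value property.
\end{proof}

\begin{definition}
\label{dwedge}
We call $u$ \emph{wedge-like} on a set $E\subset\{y\neq0\}$ if $u>0$ and $|\sgn(y)\,p+i|\leq1/10$ on $E$.
\end{definition}

The model is $u=|y|$, for which $p=-i\sgn(y)$ and $q=-1$.

\begin{lemma}
\label{Lcone}
There is an absolute constant $\delta\in(0,1)$ with the following property. If $u$ is admissible on $B_1$, $u(0)=0$, and $\int_{B_1}|q+1|^{1/2}\leq\delta$, then $u$ is wedge-like on
\[
E:=\{1/8\leq|z|\leq1/4,\ |y|\geq|z|/2\}.
\]
\end{lemma}
\begin{proof}
Suppose $u_j$ are counterexamples with $\int_{B_1}|q_j+1|^{1/2}\to0$. Since $q_j+1=(p_j-i)(p_j+i)$, the distance from $p_j$ to $\{\pm i\}$ tends to zero in $L^1(B_1)$. By the Poincar\'e inequality and Lemma \ref{Lcompact}, after subtracting constants a subsequence converges in $W^{1,1}_{\mathrm{loc}}(B_1)$. The limit is subharmonic, with gradient $(0,\pm1)$ almost everywhere. It is therefore a convex function of $y$, and $p_j\to-i\sgn(y-y_0)$ in $L^1(B_{1/2})$ for some $y_0\in\R$.

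If $y_0\neq0$, then Proposition \ref{Pclear}, rescaled to a small disk about the origin, gives $u_j(0)>0$ for large $j$. So $y_0=0$. For large $j$, the same proposition now applies on $B_{1/16}(z)$ for every $z\in E$. It shows that $u_j$ is wedge-like on $E$, a contradiction.
\end{proof}

\section{The Offset of a Row of Holes}
\label{Soffset}

\subsection{Definitions}
\begin{convention}
We fix $a:=1/16$. The square root of a complex number with negative real part is taken in the branch with $\sqrt{-1}=-i$.
\end{convention}

At any point where $u$ is wedge-like, we have
\begin{equation}
\label{Edu}
|q+1|\leq\tfrac14
\qquad\text{and}\qquad
du=\sgn(y)\re\big(\sqrt q\,dz\big).
\end{equation}

\begin{definition}
\label{doffset}
Let $\qav(z)$ be the mean of $q$ over $B_{a/2}(z)$. If $\re\qav<0$ on the segment from $z-ia$ to $z+ia$, the \emph{offset} of $u$ at $z$ is
\[
w(z):=u(z+ia)+u(z-ia)-\re\int_{z-ia}^{z+ia}\sqrt{\qav(\zeta)}\,d\zeta .
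\]
\end{definition}

For the model \eqref{Emodel}, the offset is about $2\tau\log(Q/2)$. Multiplying $u$ by a positive constant multiplies both the offset and the strengths by that constant.

\subsection{Conservation along the row}
Let $W$ denote the rectangle $(-2a,a)\times(-2a,2a)$.

\begin{lemma}
\label{Ltransport}
There is an absolute constant $\eta_1>0$ with the following property. Suppose $u$ is admissible on $B_1$ and wedge-like on $W\cap\{|y|\geq a/2\}$, and that
\[
\int_W|q+1|^{1/2}\leq\eta_1,\qquad\mu(W)\leq\eta_1 .
\]
Then $|\qav+1|\leq1/2$ on $P:=[-a,0]\times[-a,a]$, and
\[
|w(0)-w(-a)|\leq C\mu(W).
\]
\end{lemma}
\begin{proof}
The function $h:=q-\Tcal_W$ is holomorphic on $W$, so $|h+1|^{1/2}$ is subharmonic there. For $z\in P$ we have $B_a(z)\subset W$. The mean value inequality and Lemma \ref{LT}(iii) give $|h(z)+1|\leq C\eta_1$. The mean value property and Lemma \ref{LT}(iv) give
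\begin{equation}
\label{Eqav}
|\qav(z)-h(z)|\leq C\mu(W).
\end{equation}
If $\eta_1$ is small, both $h$ and $\qav$ are thus within $1/2$ of $-1$ on $P$.

For $z$ on a horizontal side of $P$, the function $q$ is holomorphic on $B_{a/2}(z)$, so $\qav(z)=q(z)$. Integrating \eqref{Edu} along these two sides shows that
\[
w(0)-w(-a)=-\re\oint_{\partial P}\sqrt{\qav}\,dz,
\]
where $\partial P$ is oriented counterclockwise. Since $\oint_{\partial P}\sqrt h\,dz=0$, the conclusion follows from \eqref{Eqav}.
\end{proof}

\subsection{The offset behind a strong hole}
We now show that a hole of strength $\tau$ produces the offset predicted by \eqref{Emodel} a fixed distance to its left, provided the holes on that side are not much stronger. Holes to its right may be far stronger than $\tau$.

\begin{prop}
\label{Pcore}
There is an absolute constant $\eta\in(0,\eta_1]$ with the following property. Let $u$ be admissible on $B_2$, with $Q\geq Q_*\geq4$ for a constant $Q_*$. Assume that
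\begin{enumerate}[label=\emph{(\alph*)}]
\item $\int_{B_2}|q+1|^{1/2}\leq\eta$;
\item the origin lies in a hole $H$ of strength $\tau\leq\eta$; and
\item each zero $x+iy\in B_{1/2}$ of $u$ lies in a hole of diameter at most $1/4$ and strength at most $8\tau+\eta\,(x^+)^3$.
\end{enumerate}
Then $w(-a)$ is defined, and $w(-a)\geq2\tau\log Q_*-C\tau$.
\end{prop}
\begin{proof}
Put $t_0:=\Lambda\tau$ and $R:=\sqrt\tau$, where $\Lambda\geq16$ is an absolute constant to be chosen in Step 1. The constant $\eta$ is chosen after $\Lambda$, small enough in particular that $t_0\leq R\leq a/2$.

\emph{Step 1: flatness down to the scale $t_0$.} In this step, $C$ does not depend on $\Lambda$ or $\eta$. Let
\[
\epsilon(t):=\frac1{t^2}\int_{B_t}|q+1|^{1/2}.
\]
We claim that $\epsilon(t)\leq\delta$ for all $t\in[t_0,2]$, with $\delta$ as in Lemma \ref{Lcone}.

Suppose first that $s\in[t_0,1/2]$ and $\epsilon(4s)\leq\delta$. Since $|p|\leq1+|q+1|^{1/2}$, \eqref{Esigma} gives $\sigma(B_{2s})\leq Cs$. By (c), a hole which meets $B_s$ has strength at most $8\tau+\eta s^3\leq s$, so it lies in $B_{2s}$ by Lemma \ref{Lhole}(i). Summing Lemma \ref{Lhole}(ii) over these holes, we get
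\begin{equation}
\label{Emass}
\sigma(B_{2s})\leq Cs,\qquad\mu(B_s)\leq C(\tau s+\eta s^4).
\end{equation}

For small $\eta$, (a) proves the claim on $[1/4,2]$. In particular $\mu(B_{1/2})\leq C\eta$. As in the proof of Lemma \ref{Ltransport}, the holomorphic function $h_0:=q-\Tcal_{B_{1/2}}$ then satisfies
\begin{equation}
\label{Eh0}
|h_0+1|\leq C\eta\quad\text{on }B_{1/4}.
\end{equation}
Now let $t\in[t_0,1/4]$, and suppose the claim holds on $[2t,2]$. Then \eqref{Emass} holds for $s\in[t,1/2]$. On $B_t$, write
\[
q+1=(h_0+1)+\Tcal_{B_{1/2}\setminus B_{2t}}+\Tcal_{B_{2t}} .
\]
By Lemma \ref{LT}(ii) and \eqref{Emass}, summing over dyadic annuli, the middle term is bounded on $B_t$ by $C(\tau/t+\eta)$. Lemma \ref{LT}(iii) and \eqref{Emass} control the last term. Altogether,
\[
\epsilon(t)\leq C(\tau/t+\eta)^{1/2}\leq C(\Lambda^{-1}+\eta)^{1/2}.
\]
Fix $\Lambda$ so that this is at most $\delta$ for all small $\eta$. The claim follows by induction over dyadic ranges of $t$. Hence \eqref{Emass} holds for all $s\in[t_0,1/2]$.

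\emph{Step 2: two paths free of holes.} By Step 1, Lemma \ref{Lcone} applies to $u(t\,\cdot)/t$ for every $t\in[t_0,1]$. So $u$ is wedge-like on
\begin{equation}
\label{Econe}
\{t_0/8\leq|z|\leq1/4,\ |y|\geq|z|/2\}.
\end{equation}
Let $\gamma_\pm$ be the segment from $z_\pm:=t_0(-1\pm i)$ to $Z_\pm:=a(-1\pm i)$. For $z\in\gamma_\pm$, the disk $B_{|z|/4}(z)$ lies in the set \eqref{Econe}. Therefore
\begin{equation}
\label{Edist}
|z-\zeta|\geq\tfrac19(|z|+|\zeta|)\qquad\text{whenever } z\in\gamma_\pm\text{ and }u(\zeta)=0 .
\end{equation}

\emph{Step 3: separating the weak holes from the strong ones.} Define
\begin{gather*}
V:=B_{1/2}\cap\{x<R\},\qquad D:=\{|z|\leq1/8,\ x\leq0\}\subset V,\\
h:=q-\Tcal_V=h_0+\Tcal_{B_{1/2}\setminus V}.
\end{gather*}
The function $h$ is holomorphic on $V$. If $z\in D$ and $\zeta\in B_{1/2}\setminus V$ is a zero of $u$, then $|z-\zeta|\geq|\zeta|/2$. This is clear when $|\zeta|\geq1/4$. Otherwise $R\leq|\zeta|<1/4$, and since $\zeta$ avoids the set \eqref{Econe}, we have $\re\zeta\geq|\zeta|/2$. By Lemma \ref{LT}(ii), \eqref{Emass} and \eqref{Eh0}, it follows that on $D$
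\begin{equation}
\label{Eh}
|h+1|\leq C(\eta+\tau/R)\leq\tfrac14,
\qquad
|h'|\leq C(\eta+\tau/R^2)\leq C .
\end{equation}

By (c), each hole meeting $V$ has strength at most $8\tau+\eta R^3\leq9\tau$. The argument for \eqref{Emass} thus gives $\mu_V(B_s)\leq C\tau s$ for all $s\geq t_0$. For $t_0\leq|z|\leq1$, we deduce
\begin{equation}
\label{Ekernels}
\int\frac{d\mu_V(\zeta)}{(|z|+|\zeta|)^2}\leq\frac{C\tau}{|z|},
\qquad
\int\frac{d\mu_V(\zeta)}{|z|+|\zeta|}\leq C\tau\log\frac2{|z|}.
\end{equation}

\emph{Step 4: comparing the offset with $u(z_\pm)$.} By \eqref{Edist} and \eqref{Ekernels}, we have $|\Tcal_V|\leq C\tau/|z|$ on $\gamma_\pm$. These segments lie in the convex set $D$. Writing $c:=1/(2\sqrt{h(0)})$ and using \eqref{Edu} and \eqref{Eh}, we find on $\gamma_\pm$ that
\[
\sqrt q-\sqrt h=\frac{\Tcal_V}{\sqrt q+\sqrt h}=c\,\Tcal_V+O\Big(\tau+\frac{\tau^2}{|z|^2}\Big).
\]
The function $\Phi:=\Ccal\mu_V$ is holomorphic near $\gamma_\pm$, and on these segments
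\[
\Tcal_V=-\Phi'+O\big(\tau\log(2/|z|)\big).
\]
Since $t_0\geq\tau$, each error term has integral $O(\tau)$ along $\gamma_\pm$. Let $G$ be a primitive of $\sqrt h$ near $D$. Integrating \eqref{Edu} along $\gamma_\pm$ gives
\begin{equation}
\label{Epaths}
u(Z_\pm)-u(z_\pm)=\pm\re\big[G-c\,\Phi\big]_{z_\pm}^{Z_\pm}+O(\tau).
\end{equation}

We now add the two equations \eqref{Epaths}. The values of $\Phi$ may be as large as $\tau\log(1/\tau)$, but only differences at conjugate points appear in the sum. By \eqref{Edist} and \eqref{Ekernels},
\[
|\Phi(z)-\Phi(\bar z)|\leq\frac1\pi\int\frac{|z-\bar z|\,d\mu_V(\zeta)}{|z-\zeta||\bar z-\zeta|}\leq C\tau
\qquad\text{for }z\in\gamma_+ .
\]
Moreover $|G(z_+)-G(z_-)|\leq Ct_0\leq C\tau$. Hence
\[
u(Z_+)+u(Z_-)-\re\int_{Z_-}^{Z_+}\sqrt h\,dz=u(z_+)+u(z_-)+O(\tau).
\]
For $z$ on the segment from $Z_-$ to $Z_+$, the disk $B_{a/2}(z)$ lies in $D$. Lemma \ref{LT}(iv) gives $|\qav(z)-h(z)|\leq C\mu(V)\leq C\tau$. So $w(-a)$ is defined when $\eta$ is small, and
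\begin{equation}
\label{Ewu}
w(-a)=u(z_+)+u(z_-)+O(\tau).
\end{equation}

\emph{Step 5: matching.} Let $m$ be the mean of $u$ over $B_{2t_0}$. Since $2t_0\geq\pi\tau$, Lemma \ref{Lhole}(i) and (iii) give $m\geq\tau(\log Q_*-\frac12)$. By the Poincar\'e inequality and Step 1,
\[
\int_{B_{2t_0}}|u-m|\leq Ct_0\int_{B_{2t_0}}|p|\leq Ct_0^3 .
\]
By Step 2, $u$ is harmonic on the disks $B_{t_0/4}(z_\pm)\subset B_{2t_0}$. The mean value property yields
\[
u(z_\pm)\geq m-Ct_0\geq\tau\log Q_*-C\tau,
\]
and \eqref{Ewu} finishes the proof.
\end{proof}

\section{Stagnation Points}
\label{Sstag}

\subsection{Creases cannot reach the vertex}
\begin{proof}[Proof of Theorem \ref{Tsector}]
Assume that \eqref{Ecrease} holds.

\emph{Step 1: passage to a half-strip.} Let $M$ be a large constant, and put $\kappa:=N/M$. Compose $u$ with $z\mapsto e^{z/M}$, keeping the names $u$ and $Q$ for the new solution and its coefficient. By Remark \ref{Rscale}, if $M$ is large then $u$ is admissible on $\{x<0,\ |y|<10\}$. For $X<-10$, set
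\[
A(X):=\kappa e^{-10\kappa}S(e^{(X+10)/M}),\qquad
u_X:=\frac{u(X+\cdot)}{A(X)},\qquad
Q_X:=\frac{Q(X+\cdot)}{A(X)}.
\]
Write $p_X,q_X,\sigma_X$ for the quantities associated to $u_X$. By \eqref{Ecrease}, admissibility and Lemma \ref{Lcompact}, as $X\to-\infty$ we have
\begin{equation}
\label{Elimit}
u_X\to\kappa^{-1}|\im e^{\kappa z}|\quad\text{in }W^{1,1}(B_8),
\qquad
\inf_{B_8}Q_X\to\infty .
\end{equation}
On $B_8$, the limit of $p_X$ is $-i\sgn(y)e^{\kappa z}$, which is within $C\kappa$ of $-i\sgn(y)$. We fix $M$ so large that $e^\kappa\leq2$ and the following statements are true for all sufficiently negative $X$.
\begin{enumerate}[label={(\Alph*)}]
\item $\int_{B_3}|q_X+1|^{1/2}\leq\eta$, $\ \sigma_X(B_4)\leq C$, and $u_X\leq C$ on $B_4$.
\item $u_X$ is wedge-like on $B_3\cap\{|y|\geq a/4\}$.
\item Each zero of $u_X$ in $B_3$ lies in a hole. The diameters and strengths of these holes tend to zero uniformly as $X\to-\infty$. At least one of them meets $B_1$.
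\end{enumerate}
Here $\eta$ is the constant of Proposition \ref{Pcore}. Item (A) follows from \eqref{Elimit}, \eqref{Esigma} and the subharmonicity of $u_X$. Item (B) follows from Proposition \ref{Pclear}, rescaled to disks of radius $a/4$.

For (C), note that the free boundary of $u_X$ in $B_4$ has length at most $\sigma_X(B_4)/\inf_{B_4}Q_X$, which tends to zero. The area of $\{u_X=0\}\cap B_4$ also tends to zero, because the limit in \eqref{Elimit} is positive almost everywhere. Fix $\rho\in(0,1/8)$. For $X$ sufficiently negative, each $z\in B_3$ is then the center of a circle, of radius between $\rho/2$ and $\rho$, which misses the free boundary and is not contained in $\{u_X=0\}$. On this circle $u_X>0$. So if $u_X(z)=0$, then $z$ lies in a hole of diameter at most $2\rho$. The strengths tend to zero by Lemma \ref{Lhole}(iii) with $t=1$. Finally, the limit in \eqref{Elimit} is not harmonic on $B_1$, so $u_X$ has a zero there.

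Computing $\int_{B_1(X+s)}u$ in two ways from \eqref{Elimit} shows that $A(X+s)/A(X)\to e^{\kappa s}$, uniformly for $|s|\leq1$. With $\lambda:=\kappa/2$, it follows that
\begin{equation}
\label{Edecay}
e^{-\lambda X}A(X)\to0\qquad\text{as }X\to-\infty .
\end{equation}

\emph{Step 2: choice of a hole.} Fix a very negative $X_0$, and let $\Fcal$ be the family of holes of $u$ which meet $\{x\leq X_0,\ |y|\leq1\}$. By (B) and (C), they have diameter at most $1/4$ and lie in $\{|y|<a/4\}$. For $H\in\Fcal$, let $z_H$ be a leftmost point of $H$, and let $x_H:=\re z_H$. By Lemma \ref{Lhole}, only finitely many $H\in\Fcal$ have $x_H$ in a given bounded interval. By (C) and \eqref{Edecay}, the numbers $x_H$ are unbounded below, and $e^{-\lambda x_H}\tau_H\to0$ as $x_H\to-\infty$. Hence there are holes $H_0\in\Fcal$, with $X:=x_{H_0}$ arbitrarily negative, such that
\begin{equation}
\label{Erecord}
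e^{-\lambda x_{H'}}\tau_{H'}\leq e^{-\lambda X}\tau_{H_0}
\qquad\text{for all }H'\in\Fcal\text{ with }x_{H'}\leq X .
\end{equation}

Take such a hole. Below, $o(1)$ refers to the limit $X\to-\infty$. After multiplying $u$, $Q$ and $A$ by a constant, we may assume that $A(X)=1$. Put
\[
f(H'):=\big(e^{-\lambda(x_{H'}-X)}\tau_{H'}\big)^{1/3},\qquad\omega:=\tfrac12\eta^{1/3}.
\]
Among the holes of $\Fcal$ with $X\leq x_{H'}\leq X+2$, let $H$ maximize $f(H')-\omega(x_{H'}-X)$. The maximum is at least $f(H_0)>0$, while $\tau_H=o(1)$ by (C). Therefore $x_H-X=o(1)$. By maximality and \eqref{Erecord},
\[
f(H')\leq f(H)+\omega\,(x_{H'}-x_H)^+
\qquad\text{for all }H'\in\Fcal\text{ with }x_{H'}\leq X+2 .
\]
Write $\tau:=\tau_H$. Cubing, and using $f(H)^3\leq\tau$ and $e^{2\lambda}\leq2$, we obtain
\begin{align}
\label{Eleft}
\tau_{H'}&\leq e^{\lambda(x_{H'}-x_H)}\tau&&\text{if }x_{H'}\leq x_H,\\
\label{Eright}
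\tau_{H'}&\leq8\tau+\eta\big((x_{H'}-x_H)^+\big)^3&&\text{if }x_{H'}\leq X+2 .
\end{align}

\emph{Step 3: the lower bound.} For $j\geq1$, set $z_j:=z_H-ja$ and $x_j:=\re z_j$. When $X$ is sufficiently negative, $B_2(z_H)\subset B_3(X)$. By (A), (C) and \eqref{Eright}, Proposition \ref{Pcore} applies to $u(z_H+\cdot)$ with $Q_*:=\inf_{B_3}Q_X$. It gives
\begin{equation}
\label{Elower}
w(z_1)\geq2\tau\log Q_*-C\tau .
\end{equation}

\emph{Step 4: the upper bound.} Let $j\geq1$. A hole $H'$ which meets $z_j+W$ lies in $B_1(x_j)$ and has $x_{H'}\leq x_H-(j-1)a$. By Lemma \ref{Lhole}(ii), (A) and (C),
\[
\mu(z_j+W)\leq CA(x_j)\,\tau_j,
\]
where $\tau_j$ is the largest strength of such a hole, or zero if there is none. By (C), $\tau_j/A(x_j)=o(1)$ uniformly in $j$. Together with (A), (B) and $|\im z_j|<a/4$, this shows that Lemma \ref{Ltransport} applies to $u(z_j+\cdot)/A(x_j)$. Undoing the normalization and using \eqref{Eleft}, we get
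\[
|w(z_j)-w(z_{j+1})|\leq C\,\frac{\mu(z_j+W)}{A(x_j)}\leq C\tau_j\leq Ce^{-\lambda(j-1)a}\tau .
\]
The same lemma and (A) give $|w(z_j)|\leq CA(x_j)$, which tends to zero as $j\to\infty$ by \eqref{Edecay}. Summing over $j$ yields
\[
w(z_1)\leq\frac{C\tau}{1-e^{-\lambda a}} .
\]
Since $\tau>0$, comparison with \eqref{Elower} bounds $Q_*$ independently of $X$. This contradicts \eqref{Elimit}.
\end{proof}

\subsection{Corners and cusps}
For the rest of the paper, $u$ is a weak solution of \eqref{Ewave} satisfying \eqref{Egrowth}, the origin is a stagnation point, and $u_r:=r^{-3/2}u(r\,\cdot)$. Each $u_r$ satisfies \eqref{Egrowth} and is a classical solution with $Q=\sqrt y$ on convex open subsets of its domain in $\{y>0\}$. We need the classification of blow-up limits from \cite[Sections 4 and 10]{VW}.

\begin{theorem}[Varvaruca-Weiss]
\label{TVW}
As $r\to0$, the functions $u_r$ converge locally uniformly to a limit $u_0$, and $\int_{B_1}y\chi_{\{u_r>0\}}$ converges to a number $\Theta$. One of three cases occurs.
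\begin{enumerate}[label=\emph{(\alph*)}]
\item $u_0=u_*$ and $\Theta=\int_{B_1}y\chi_{\{u_*>0\}}$.
\item $u_0=0$ and $\Theta=0$.
\item $u_0=0$ and $\Theta=\int_{B_1}y^+$. In this case there is an integer $N\geq2$ such that, with $S(r)^2:=r^{-1}\int_{\partial B_r}u^2\,ds$, the functions $u(r\,\cdot)/S(r)$ converge in $L^2(B_1)$ to a positive multiple of $|\im z^N|\chi_{\{y>0\}}$.
\end{enumerate}
\end{theorem}

Case (b) describes a horizontal cusp. It is excluded in \cite{VW} when $C_0=1$, by comparing the length of the free boundary with the flux out of the cusp. See also \cite{McCurdy} for minimizers. The next lemma writes this comparison as a differential inequality, which works for any $C_0$. It also removes cusps attached to a corner.

\begin{lemma}
\label{Lcusp}
Case \emph{(b)} of Theorem \ref{TVW} does not occur. In case \emph{(a)}, for each $k<1/\sqrt3$, the function $u$ vanishes on $\{y\leq k|x|\}$ near the origin.
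\end{lemma}
\begin{proof}
Assume (a) or (b). Let $B_{2\rho}(z)$ be a disk whose closure lies in $B_1\cap\{y>0\}$ and misses the support of $u_0$. In this disk $\Delta u_r\to0$ as measures, so the length of the free boundary of $u_r$ tends to zero. By the value of $\Theta$ and Fatou's lemma, so does the area of $\{u_r>0\}$. For small $r$ there is therefore a circle about $z$, of radius between $\rho$ and $2\rho$, on which $u_r=0$. By the maximum principle, $u_r=0$ on $B_\rho(z)$.

By scaling, for each $\varepsilon>0$, the function $u$ vanishes near the origin on $\{\varepsilon|x|\leq y\leq k|x|\}$ in case (a), and on $\{y\geq\varepsilon|x|\}$ in case (b). It remains to show that
\[
v:=u\,\chi_{\{y<|x|/2\}}
\]
vanishes near the origin. In case (b), this contradicts $0\in\partial\{u>0\}$.

On a narrow vertical strip about the origin, $v$ is Lipschitz, nonnegative, and harmonic where positive. Hence it is subharmonic there. Let $g(x):=\sup\{y:v(x,y)>0\}$, with $g(x):=0$ if this set is empty. Then $g$ is lower semicontinuous, and $g(x)=o(|x|)$ by the previous paragraph. Put
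\[
I(s):=\int_{-s}^s\sqrt{g(x)}\,dx=o(s^{3/2}).
\]
If $g(x)>0$, then $(x,g(x))$ lies on the free boundary, where $\Delta v$ has density at least $\sqrt y$. Projection to the $x$-axis does not increase length, so $I(s)\leq\Delta v(\{|x|<s\})$. Now test $\Delta v$ against cutoff functions of $x$ which decrease to $\chi_{[-s,s]}$. Using \eqref{Egrowth}, we find for almost every small $s$ that
\[
I(s)\leq\tfrac23\sqrt{C_0}\,\big(g(s)^{3/2}+g(-s)^{3/2}\big)\leq\sqrt{C_0}\,I'(s)^3 .
\]
If $I$ were positive for all small $s>0$, the derivative of $I^{2/3}$ would be bounded below by a positive constant. This is incompatible with $I(s)=o(s^{3/2})$. So $I(s)=0$ for some $s>0$, and $v=0$ on $\{|x|<s\}$.
\end{proof}

For the regularity of the two sides of a corner, we use the following case of De Silva's theorem \cite[Theorem 1.1]{DeSilva}.

\begin{theorem}[De Silva]
\label{TDS}
There are absolute constants $\bar\varepsilon>0$ and $\gamma\in(0,1)$ with the following property. Let $v$ be a classical solution of \eqref{Ebern} on $B_1$, with $0\in\partial\{v>0\}$, $Q(0)=1$ and $|\nabla Q|\leq\bar\varepsilon$. If $(y-\bar\varepsilon)^+\leq v\leq(y+\bar\varepsilon)^+$ on $B_1$, then the free boundary of $v$ in $B_{1/2}$ is a graph over the $x$-axis with $C^{1,\gamma}$ norm at most $C$.
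\end{theorem}

\subsection{Main results}
\begin{proof}[Proof of Theorem \ref{Tmain}]
After a horizontal translation and a rescaling, we may assume that $z_0=0$ and $B_1\subset\Omega$. Suppose case (c) of Theorem \ref{TVW} occurs. On the sector
\[
\{0<|z|<1,\ |\arg z-\pi/N|<\pi/(2N)\},
\]
the height $y$ is comparable to $|z|$. So $u$ is a classical solution there, with $Q=\sqrt y$ and $|z||\nabla\log Q|$ bounded. Rotation by $-\pi/N$ centers this sector on the positive real axis and preserves $|\im z^N|$. Since $u_0=0$, we have $S(r)=o(r^{3/2})$, whereas $rQ(r)$ is a constant multiple of $r^{3/2}$. Thus \eqref{Ecrease} holds for a constant multiple of $S$, contrary to Theorem \ref{Tsector}. Lemma \ref{Lcusp} excludes case (b). So case (a) occurs, which proves (1).

By (1), for small $r$ the function $u_r$ is positive on any given compact subset of $\{y>|x|/\sqrt3\}$. By Lemma \ref{Lcusp}, it vanishes on any given compact subset of $\{y<|x|/\sqrt3\}$. Hence the free boundaries of $u_r$ converge, locally in Hausdorff distance, to the two rays $y=|x|/\sqrt3$.

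Let $z_1$ be a free boundary point of $u_r$ with $1/2\leq|z_1|\leq2$. Near the rays and away from the origin, $u_*$ is the positive part of a smooth function whose gradient on the rays has length $\sqrt y$. So if we first fix $\rho$ small and then take $r$ small, a rotation of $u_r(z_1+\rho\,\cdot)/(\rho Q(z_1))$ satisfies the hypotheses of Theorem \ref{TDS}, for every such $z_1$. The resulting uniform $C^{1,\gamma}$ bounds improve the Hausdorff convergence. In $\{1/2\leq|z|\leq2\}$, the free boundary of $u_r$ consists of two arcs which converge to the rays in $C^1$. This proves (2).

By (2), each stagnation point has a neighborhood which contains no other stagnation point and in which $\{u=0\}$ is connected. Every other point of $\Omega$ has a neighborhood in which the free boundary is either empty or a single smooth arc in $\{y>0\}$. The last assertion follows.
\end{proof}

\begin{remark}
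\label{Rsharp}
Stationarity and \eqref{Egrowth} alone do not imply Theorem \ref{Tmain}. By the Cauchy-Kovalevskaya theorem, there is a harmonic function $\psi$ near the origin which vanishes on the parabola $y=x^2$ and has upward normal derivative $x$ there. Then $\psi=xy+O(|z|^3)$, and $|\nabla\psi|^2=y$ on the parabola. The function $u=|\psi|\chi_{\{y>x^2\}}$ is stationary, satisfies \eqref{Egrowth} near the origin, and has a horizontally flat point with $N=2$. It violates the Bernoulli condition only on the nearly vertical arc where $\psi$ changes sign. Theorem \ref{Tsector} says that no row of bubbles can replace such an arc all the way to the stagnation point.
\end{remark}

\end{document}
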